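\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathbb{C}^2}
\newcommand{\PP}{\mathbb{P}^2}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand\hR[1]{\widehat{#1}_{\operatorname{rat}}}

\begin{document}
\title[Curves in rational hulls]{Analytic curves in the rational hulls of Klein bottles and projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

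\begin{abstract}
We show that the rational hull of every totally real Klein bottle in $\CC$ contains an analytic curve of finite area with boundary in the Klein bottle. In the real-analytic case, the curve is the image of a compact bordered Riemann surface. A curve of finite area is also found in the rational hull of every smoothly embedded projective plane, whatever its complex tangencies. Both results follow from a general existence theorem for analytic curves in the complement of a real surface, which is proved with the Seiberg--Witten equations.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}

The Klein bottle can be embedded in $\CC$ as a {\em totally real} surface, one with no complex tangent line. Rudin \cite{Ru81} wrote down such an embedding. It has no Lagrangian embedding, by a theorem of Shevchishin \cite{Sh09} that was reproved by Nemirovski \cite{Ne09}. According to Duval and Sibony \cite{DuSi95}, a rationally convex totally real surface is Lagrangian for some K\"ahler form. Hence, when $S$ is a totally real Klein bottle, the {\em rational hull}
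\[
\hR S=\{z\in\CC: Q(z)\in Q(S)\ \text{for every polynomial}\ Q\}
\]
is strictly larger than $S$. This argument does not say what the additional points are. Anderson, Gupta and Stout \cite{AGS} asked how the dimension of the hull is constrained. For Rudin's example, they showed that the hull is obtained by attaching one analytic annulus. Their computation depends on a rational function that maps the surface onto a curve in the plane.

In this paper, we show that an attached curve is always present. By a {\em curve attached to $S$} we mean a nonempty, bounded, closed analytic subset $V$ of $\CC\setminus S$ that has pure dimension one and finite area. In particular, $\overline V\setminus V\subset S$. Surfaces are smooth and embedded, and normal Euler numbers refer to the complex orientation of $\CC$.

\begin{theorem}\label{thm_hull}
Let $S\subset\CC$ be one of the following:
\begin{enumerate}
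\item[(a)] a totally real Klein bottle or, more generally, a Klein bottle with nonnegative normal Euler number;
\item[(b)] a real projective plane.
\end{enumerate}
Then $\hR S$ contains a curve attached to $S$.
\end{theorem}

Thus Rudin's Klein bottle, whose hull contains a single irreducible curve, is extremal among all totally real Klein bottles. The theorem contains Shevchishin's result for $\CC$. It also shows that no smooth projective plane in $\CC$ is rationally convex.

Hulls need not contain any analytic disc \cite{St63}. This happens even for polynomial hulls of smooth surfaces in $\C^3$, as shown by Izzo and Stout \cite{IzSt18}. For a closed totally real surface in $\CC$, Alexander \cite{Al96} found a bounded analytic disc whose boundary, except possibly for one point, lies in the surface. That disc may have infinite area (see \cite{Al99}), and it need not lie in the rational hull. Duval and Gayet \cite{DuGa14} asked whether a totally real torus always bounds a compact Riemann surface, and proved this for unknotted tori in the unit sphere. Corollary~\ref{cor_analytic} answers the corresponding question for all real-analytic totally real Klein bottles.

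Nemirovski and Siegel \cite{NeSi16} determined which disc bundles over surfaces occur as rationally convex strictly pseudoconvex domains in $\CC$. Two bundles occur as strictly pseudoconvex domains but not as rationally convex ones: one lies over the Klein bottle, the other over the projective plane. Theorem~\ref{thm_hull} exhibits a curve in both cases, and it assumes nothing about Stein neighborhoods of $S$.

We deduce Theorem~\ref{thm_hull} from a statement of Riemann--Roch type. Let $\PP$ be the complex projective plane, $H$ the line at infinity, and $\s_0$ the canonical spin$^c$ structure of $\PP$. Let $S\subset\CC$ be a closed surface. A {\em filling} of $\PP\setminus S$ is a closed connected oriented $4$-manifold $X$ obtained by removing a tubular neighborhood of $S$ from $\PP$ and gluing in any compact oriented $4$-manifold with the same boundary. We regard $\PP\setminus S$ as an open subset of $X$. No complex or symplectic structure is required on the new piece. The general result is the following.

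\begin{theorem}\label{thm_main}
Let $X$ be a filling of $\PP\setminus S$ with $b_1(X)=0$ and $b^+(X)=1$. Let $E$ be a complex line bundle on $\PP\setminus S$ whose degree on $H$ is nonnegative. Suppose that $\s_0\otimes E$ extends to a spin$^c$ structure $\s$ on $X$ with
\[
c_1(\s)^2\geq 2\chi(X)+3\sigma(X).
\]
Then there is a holomorphic $1$-chain $\Gamma$ in $\PP\setminus S$, with nonnegative multiplicities and finite area, such that
\begin{equation}\label{eq_dual}
\int_\Gamma\eta=\int_{\PP\setminus S} c_1(E)\wedge\eta
\end{equation}
for every closed $2$-form $\eta$ with compact support in $\PP\setminus S$. If $E$ is topologically nontrivial, then $\Gamma\neq0$.
\end{theorem}

The complement of a nonorientable surface carries a nontrivial line bundle of order two. For this bundle, \eqref{eq_dual} confines $\Gamma$ to the rational hull, and the last assertion keeps $\Gamma$ from vanishing. It then remains to find a filling. We use regluings of the tubular neighborhood of the kinds introduced by Luttinger \cite{Lu95}, Nemirovski \cite{Ne09} and Price \cite{Pr77}.

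The idea of obtaining curves from the Seiberg--Witten equations with a large perturbation is due to Taubes \cite{Ta96}. The closest precedent is his work \cite{Ta99} on curves bounded by the zero circles of a harmonic form. Nemirovski \cite{Ne99} applied Seiberg--Witten theory to envelopes of holomorphy of real surfaces. Here the perturbation tends to infinity while the metric degenerates along $S$, and the two rates are matched so that the energy stays bounded. Our control of the scalar curvature by collapsing circles is modeled on LeBrun \cite{Le99}. The passage to the limit uses the Jacobian method of \cite{ABO05}, in the gauge-invariant form of \cite{PPS24}; we prove what we need of it.

We do not determine the topology of the curve. Nor do we obtain anything about the question of Duval and Gayet for tori.

\section{Proof of Theorem~\ref{thm_main}}\label{sec_proof}

Let $g$ and $\omega$ be the Fubini--Study metric and its K\"ahler form. The letter $C$ denotes constants independent of the small parameter $\eps$.

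We will use the following observation twice. {\em If $p\in\PP\setminus\hR S$, there is a closed $(1,1)$-form $\eta_p\geq0$, with compact support in $\PP\setminus S$, that is positive definite at $p$.} Indeed, some projective curve $D$ passes through $p$ and avoids $S$. (Take $D=H$ if $p\in H$.) We obtain $\eta_p$ by averaging the currents $[\gamma D]$, $\gamma\in PU(3)$, against a smooth bump function concentrated near the identity.

\subsection*{The metrics}
Let $t$ be the distance to $S$ in $\PP$, and let $\Om_\eps=\{t\geq2\eps\}$.

\begin{lemma}\label{lem_metric}
For small $\eps>0$, there are a metric $g_\eps$ and a closed $2$-form $\tau_\eps$ on $X$ such that
\begin{enumerate}
\item[(i)] $g_\eps=g$ and $\tau_\eps=\omega/2$ on $\Om_\eps$;
\item[(ii)] $[\tau_\eps]$ is a fixed positive multiple of the Poincar\'e dual of $H$;
\item[(iii)] with respect to $g_\eps$,
\[
\int_X\scal^2\leq C\eps^{-2}\qquad\text{and}\qquad\int_{X\setminus\Om_\eps}|\tau_\eps|^2\leq C\eps^2 .
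\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi:Y\to S$ be the unit normal bundle. The normal exponential map identifies a punctured neighborhood of $S$ with $(0,t_0)\times Y$. We write $X$ as the union of $\PP\setminus S$, a collar $[-2,0]\times Y$, and a compact manifold $Z$.

Let $g_S$ be the induced metric on $S$, and let $\theta$ be the connection form of the normal connection, which is defined up to sign. For a function $h$ of $t$ with $0<h\leq1$, put
\[
g_h=dt^2+\pi^*g_S+h^2\theta^2 .
\]
Its scalar curvature is $\scal(g_S)-2h''/h-\frac12h^2|d\theta|^2$. Its volume element is $h\,dt$ times a fixed density on $Y$. So, for any interval $I$,
\begin{equation}\label{eq_scal}
\int_{I\times Y}\scal^2\leq C\int_I\Big(1+\frac{(h'')^2}{h}\Big)\,dt .
\end{equation}

The choice $h(t)=t$ gives a metric $g'$ that is smooth across $S$ and agrees with $g$ along $S$. Fix a smooth function $\phi:\rl\to[0,1]$ equal to $0$ near $(-\infty,1]$ and to $1$ near $[2,\infty)$. For $\eps\leq t\leq2\eps$, let
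\[
g_\eps=g'+\phi(t/\eps)(g-g').
\]
Since $g-g'=O(t)$, the curvature of this region is $O(1/\eps)$. Its volume is $O(\eps^2)$.

For $-2\leq t\leq\eps$, let $g_\eps=g_h$, where
\[
h(t)=\begin{cases}
\eps\,k(t/\eps)+\eps^2\,l(t/\eps),& 0\leq t\leq\eps,\\
\eps^2,& -1\leq t\leq0,\\
\eps^2+(1-\eps^2)\,b(t),& -2\leq t\leq-1 .
\end{cases}
\]
Here $k,l,b$ are fixed smooth functions with values in $[0,1]$, chosen as follows. We take $l=1$ on $[0,\frac12]$ and $l=0$ near $1$. We take $b=1$ near $-2$ and $b=0$ near $-1$. Finally, $k$ is the fourth power of a smooth function, vanishes near $0$, and satisfies $k(x)=x$ on $[\frac12,1]$.

Then $(k'')^2\leq Ck$. It follows that $(h'')^2/h$ is $O(\eps^{-3})$ on $[0,\eps]$ and $O(\eps^{-2})$ on $[-2,0]$. Near $t=-2$ the metric does not depend on $\eps$, and we extend it over $Z$ by a fixed metric. The first estimate in (iii) now follows from \eqref{eq_scal}.

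Next, write $\omega=d\lambda$ on $\CC$, and let $\lambda_S$ be the pull-back of $\lambda$ to $S$. Near $S$, the homotopy formula for the radial retraction gives $\lambda=\pi^*\lambda_S+\mu+dv$, where $v$ is a smooth function and $\mu$ is a smooth $1$-form with $|\mu|=O(t)$. Define a $1$-form on $X\setminus H$ by
\[
\lambda_\eps=\begin{cases}
\lambda&\text{on }\Om_\eps\setminus H,\\
\pi^*\lambda_S+\phi(t/\eps)\mu+d\big(\phi(t/\eps)v\big)&\text{for }0\leq t\leq2\eps,\\
\phi(t+2)\,\pi^*\lambda_S&\text{for }-1\leq t\leq0,
\end{cases}
\]
and $\lambda_\eps=0$ elsewhere. The form $\tau_\eps=\frac12d\lambda_\eps$ extends across $H$ as $\omega/2$. It is exact off $H$, and its integral over $H$ is a fixed positive number. This gives (ii). Outside $\Om_\eps$, it is supported in $\{-1\leq t\leq2\eps\}$. There it is bounded independently of $\eps$, and that region has volume $O(\eps^2)$.
\end{proof}

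\subsection*{The equations}
We refer to \cite{Mo96} for the basic theory. Let $\s$ be a spin$^c$ structure on $X$, and let $\rho$ denote Clifford multiplication. For a positive spinor $\Phi$, define a real self-dual form $q(\Phi)$ by
\[
\langle q(\Phi),\xi\rangle=\tfrac12\langle\rho(i\xi)\Phi,\Phi\rangle\qquad\text{for all real self-dual }\xi .
\]
Then $|q(\Phi)|=|\Phi|^2/\sqrt2$. For a spin$^c$ connection $A$, let $f$ be $i$ times the curvature of the determinant line. It is a closed real form representing $2\pi c_1(\s)$. The Weitzenb\"ock formula reads
\begin{equation}\label{eq_weitz}
\int_X|D_A\Phi|^2=\int_X\Big(|\nabla_A\Phi|^2+\tfrac14\scal\,|\Phi|^2-\langle q(\Phi),f^+\rangle\Big).
\end{equation}
With respect to $g_\eps$, we consider the equations
\begin{equation}\label{eq_sw}
D_A\Phi=0,\qquad f^+=\eps^{-2}\big(\tau_\eps^+-q(\Phi)\big).
\end{equation}
After $\Phi$ is rescaled, these are the Seiberg--Witten equations with perturbation $\eps^{-2}\tau_\eps^+$.

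\begin{prop}\label{prop_limit}
Let $\s$ be any spin$^c$ structure on a filling $X$, and write its restriction to $\PP\setminus S$ as $\s_0\otimes E$. If \eqref{eq_sw} has solutions for a sequence $\eps\to0$, then there is a chain $\Gamma$ with all the properties listed in Theorem~\ref{thm_main}.
\end{prop}

\begin{proof}
We omit the subscript $\eps$ from the solutions and from $\tau_\eps$. We pass to subsequences without comment.

\smallskip
{\em Step 1: the energy is bounded.} Let
\[
\mathcal E=\int_X\big(|\nabla_A\Phi|^2+\eps^2|f^+|^2\big).
\]
Substitute $q(\Phi)=\tau^+-\eps^2f^+$ in \eqref{eq_weitz}, and use $f\wedge\tau=(\langle f^+,\tau^+\rangle-\langle f^-,\tau^-\rangle)\,d\mathrm{vol}$. This gives
\[
\mathcal E=2\pi c_1(\s)\cdot[\tau]+\int_X\langle f^-,\tau^-\rangle-\frac14\int_X\scal\,|\Phi|^2 .
\]
The first term does not depend on $\eps$.

For the second term, $\tau^-$ vanishes on $\Om_\eps$, so $\|\tau^-\|_{L^2}\leq C\eps$. Also,
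\[
\|f^-\|_{L^2}^2=\|f^+\|_{L^2}^2-4\pi^2c_1(\s)^2\leq\eps^{-2}\mathcal E+C .
\]
So the second term is at most $C+C\sqrt{\mathcal E}$.

For the third term, we have $|\Phi|^2\leq\sqrt2\,(|\tau|+\eps^2|f^+|)$. By Lemma~\ref{lem_metric} and the Cauchy--Schwarz inequality,
\[
\int_X|\scal|\,|\tau|\leq C,\qquad \eps^2\int_X|\scal|\,|f^+|\leq C\eps\|f^+\|_{L^2}\leq C\sqrt{\mathcal E}.
\]
Thus $\mathcal E\leq C+C\sqrt{\mathcal E}$. We conclude that $\mathcal E\leq C$ and $\eps^2\|f\|^2_{L^2}\leq C$.

\smallskip
{\em Step 2: the K\"ahler region.} On $\Om_\eps$, write $\Phi=(\alpha,\beta)$, where $\alpha$ is a section of $E$ and $\beta$ is an $E$-valued $(0,2)$-form. The connection $A$ corresponds to a unitary connection $\nabla$ on $E$, and it preserves this splitting. Let $F$ be the curvature of $\nabla$ and $f_E=iF$, so that $f-2f_E$ is the Ricci form of $g$. The equations take the standard form (see \cite[Chapter 7]{Mo96})
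\begin{equation}\label{eq_kahler}
\begin{gathered}
\dbar\alpha+\dbar^*\beta=0,\qquad F^{0,2}=c_0\,\eps^{-2}\,\bar\alpha\beta,\\
2\langle f_E,\omega\rangle=\eps^{-2}\big(1-|\alpha|^2+|\beta|^2\big)-c_0',
\end{gathered}
\end{equation}
with fixed constants $c_0,c_0'>0$. Moreover,
\[
|\omega/2-q(\Phi)|^2=\tfrac12\big(1-|\alpha|^2+|\beta|^2\big)^2+2|\alpha|^2|\beta|^2\geq\tfrac12\big(1-|\alpha|^2\big)^2+|\beta|^2 .
\]
If we put $e=|\nabla\alpha|^2+\eps^{-2}(1-|\alpha|^2)^2+\eps^2|f_E|^2$, then Step 1 gives
\begin{equation}\label{eq_energy}
\int_{\Om_\eps}e\leq C,\qquad\int_{\Om_\eps}|\beta|^2\leq C\eps^2 .
\end{equation}

Applying $\dbar$ to the first equation in \eqref{eq_kahler} yields $\dbar\dbar^*\beta+c_0\eps^{-2}|\alpha|^2\beta=0$. Pair this with $\varphi^2\beta$, where $\varphi$ is a fixed smooth function with compact support in $\PP\setminus S$. After an integration by parts, we get
\[
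\int\varphi^2\big(|\dbar^*\beta|^2+\eps^{-2}|\alpha|^2|\beta|^2\big)\leq C\int|d\varphi|^2|\beta|^2\leq C_\varphi\,\eps^2 .
\]
So, for every compact set $Q\subset\PP\setminus S$,
\begin{equation}\label{eq_local}
\int_Q|\dbar\alpha|^2\leq C_Q\,\eps^2,\qquad\int_Q|F^{0,2}|^2\leq C_Q .
\end{equation}

\smallskip
{\em Step 3: the limit current.} Fix a smooth nondecreasing function $\psi$ on $[0,\infty)$ with $\psi(x)=x$ near $0$ and $\psi=1$ on $[\frac12,\infty)$. Let $u=\psi(|\alpha|)\,\alpha/|\alpha|$. On $\Om_\eps$, define the closed real $2$-form
\[
J=f_E+d\,\mathrm{Re}\langle\nabla u,iu\rangle=m\,i\,\nabla\alpha\wedge\overline{\nabla\alpha}+w\,f_E .
\]
Here $m=\psi(|\alpha|)\psi'(|\alpha|)/|\alpha|$ and $w=1-|u|^2$. The second expression is checked by writing $\alpha$ in polar form in a local unitary frame. The functions $m$ and $w$ are bounded and nonnegative, and they vanish where $|\alpha|\geq\frac12$.

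It follows that $|J|\leq Ce$. By \eqref{eq_energy}, the forms $J/2\pi$ converge weakly on $\PP\setminus S$ to a closed current $\Gamma$ of finite mass. Since $J-f_E$ is exact, $\Gamma$ satisfies \eqref{eq_dual}.

The set $\{|\alpha|<\frac12\}$ has volume $O(\eps^2)$. So \eqref{eq_energy} and \eqref{eq_local} give
\begin{equation}\label{eq_J}
J=m\,i\,\bdy\alpha\wedge\overline{\bdy\alpha}+w\,f_E^{1,1}+R,\qquad R\to0\ \text{in}\ L^1_{\rm loc}(\PP\setminus S),
\end{equation}
where $\bdy\alpha$ is the $(1,0)$-part of $\nabla\alpha$. Where $w\neq0$, the last equation in \eqref{eq_kahler} gives $\langle f_E,\omega\rangle\geq\frac14\eps^{-2}$ for small $\eps$. Hence
\begin{equation}\label{eq_trace}
\langle J-R,\omega\rangle\geq c\,\big(m|\bdy\alpha|^2+\eps^{-2}w\big)
\end{equation}
for some $c>0$. Thus $\Gamma$ has type $(1,1)$, and $\Gamma\wedge\omega\geq0$.

We record two further facts.

\begin{enumerate}
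\item[(A)] {\em If an arc $\ell$ of length at least $\eps$ contains a point where $|\alpha|<\frac12$, then $\int_\ell e\geq c/\eps$.} Consider a subarc of length $\eps$ through that point. Either $|\alpha|\leq\frac34$ on all of it, or $|\alpha|$ varies on it by at least $\frac14$. Use the second term of $e$ in the first case, and the first term in the second.
\item[(B)] {\em If $|\alpha|\geq\frac12$ on the boundary of an oriented $2$-cell $\sigma$, then $\frac1{2\pi}\int_\sigma J$ is an integer, namely the winding number of $u|\bdy\sigma$ in a trivialization of $E|\sigma$.} This is Stokes' theorem, since $|u|=1$ on $\bdy\sigma$.
\end{enumerate}

\smallskip
{\em Step 4: $\Gamma$ is a holomorphic chain.} We work in a coordinate cube whose closure lies in $\PP\setminus S$, with real coordinates $x_1,\dots,x_4$. Let $\delta=\eps^{1/4}$. For $a\in[0,\delta)^4$, consider the cubical grid with vertices $a+\delta\Z^4$. We use only the cells that lie in a fixed slightly larger cube. Means are taken over $a$.

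By Fubini's theorem, the integral of $e$ over the $1$-skeleton has mean at most $C\delta^{-3}$. So, by (A), we have $|\alpha|\geq\frac12$ on the whole $1$-skeleton for all $a$ outside a set of relative measure $O(\eps\delta^{-3})=o(1)$. Call these values of $a$ {\em good}.

For a square $\sigma$ of the grid, let $\sigma^*$ be the dual square, oriented so that $\sigma\cdot\sigma^*=1$. Put
\[
\Gamma_a=\sum_\sigma\Big(\frac1{2\pi}\int_\sigma J\Big)\,[\sigma^*].
\]
This current is closed in the cube, because $dJ=0$. By (B), it has integer multiplicities when $a$ is good. Its mass is at most $C\delta^2\sum_\sigma\int_\sigma|J|$, and this quantity has bounded mean.

We claim that, for each test form $\xi$, the mean of $|2\pi\Gamma_a(\xi)-\int J\wedge\xi|$ is $O(\delta)$. By linearity and symmetry, we may take $\xi=\xi_0\,dx_3\wedge dx_4$. Let
\[
G(x_3,x_4)=\int J_{12}\,\xi_0\,dx_1\,dx_2,\qquad\text{so that}\qquad\int G=\int J\wedge\xi .
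\]
Only squares $\sigma$ parallel to the $(x_1,x_2)$-plane contribute to $\Gamma_a(\xi)$. For these, $\int_{\sigma^*}\xi=\delta^2\xi_0(x)+O(\delta^3)$ at every $x\in\sigma$. So $2\pi\Gamma_a(\xi)$ differs from the Riemann sum
\[
\delta^2\sum_{y\in(a_3,a_4)+\delta\Z^2}G(y)
\]
by $O(\delta)$ in the mean. Since $dJ=0$, we have $\bdy_jJ_{12}=\bdy_2J_{1j}-\bdy_1J_{2j}$ for $j=3,4$. Integration by parts in $x_1$ and $x_2$ then gives $\int|\nabla G|\leq C_\xi\int|J|\leq C_\xi'$. By the Poincar\'e inequality on squares of side $\delta$, the Riemann sum differs from $\int G$ by $O(\delta)$ in the mean. This proves the claim.

Applying the claim to a countable dense set of test forms, we can choose good values $a=a(\eps)$ for which the currents $\Gamma_a$ have bounded mass and converge to $\Gamma$. By the Federer--Fleming compactness theorem \cite[4.2.17]{Fe69}, $\Gamma$ is locally rectifiable with integer multiplicities.

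Since $\Gamma$ has type $(1,1)$, almost all of its tangent planes are complex lines. Since $\Gamma\wedge\omega\geq0$, they carry the complex orientation. King's theorem \cite{Ki71} states that a closed, positive, locally rectifiable current is a holomorphic chain with nonnegative multiplicities. So $\Gamma$ is such a chain.

\smallskip
{\em Step 5: if $\Gamma=0$, then $E$ is trivial.} Suppose $\Gamma=0$. By \eqref{eq_trace}, both $m|\bdy\alpha|^2$ and $\eps^{-2}w$ tend to $0$ in $L^1_{\rm loc}$. Since $0\leq w\leq1$,
\[
\int_Qw\,|f_E|\leq\Big(\int_Q\eps^{-2}w\Big)^{1/2}\Big(\int_Q\eps^2|f_E|^2\Big)^{1/2}\to0
\]
for every compact $Q$. So, by \eqref{eq_J}, $J\to0$ in $L^1_{\rm loc}$.

Fix a smooth triangulation of the complement $W$ of an open tubular neighborhood of $S$. Move it by elements $\gamma$ of a small fixed neighborhood of the identity in $PU(3)$. The group acts transitively. So, averaged over $\gamma$, the integral of $e$ over the moved $1$-skeleton is bounded, and the integral of $|J|$ over the moved $2$-skeleton tends to $0$.

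By (A), for small $\eps$ there is a $\gamma$ such that $|\alpha|\geq\frac12$ on the moved $1$-skeleton and $\int_\sigma|J|<2\pi$ for every moved $2$-simplex $\sigma$. By (B), $u$ extends from the $1$-skeleton to a nowhere vanishing section over the $2$-skeleton. Hence $c_1(E)=0$ in $H^2(\gamma W;\Z)$. The inclusion $\gamma W\subset\PP\setminus S$ is a homotopy equivalence, so $E$ is trivial.
\end{proof}

\subsection*{Existence of solutions}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
We recall the wall-crossing formula \cite{KrMr94,LiLi95}. Given a metric on $X$, let $\zeta$ be a self-dual harmonic form with $[\zeta]\cdot H>0$. The pairs consisting of a metric and a self-dual perturbation $\nu$ fall into two chambers, according to the sign of
\[
\int_X\nu\wedge\zeta-2\pi c_1(\s)\cdot[\zeta].
\]
When $b_1=0$, $b^+=1$ and $c_1(\s)^2\geq2\chi+3\sigma$, the Seiberg--Witten invariants of $\s$ in the two chambers differ by $\pm1$. So, in at least one chamber, the equations are solvable for every pair.

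By Lemma~\ref{lem_metric}(ii), for small $\eps$ each of the classes $\eps^{-2}[\tau_\eps]\pm2\pi c_1(\s)$ has positive square and positive product with $H$. Since $b^+=1$, each has positive product with $[\zeta]$. Thus $(g_\eps,\eps^{-2}\tau_\eps^+)$ always lies in one chamber, and $(g_\eps,-\eps^{-2}\tau_\eps^+)$ always lies in the other.

Suppose the equations are solvable in the second chamber. Charge conjugation then gives solutions of \eqref{eq_sw} for the conjugate structure $\bar\s$. The restriction of $\bar\s$ to $\PP\setminus S$ is $\s_0\otimes E'$, where $E'=\mathcal O(-3)\otimes E^{-1}$ has negative degree on $H$. Proposition~\ref{prop_limit} gives a nonnegative chain $\Gamma'$ that satisfies \eqref{eq_dual} for $E'$. Take $\eta=\eta_p$ with $p\in H$, which is an average of lines close to $H$. Then the left side of \eqref{eq_dual} is nonnegative and the right side is negative, a contradiction.

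So \eqref{eq_sw} is solvable for $\s$ for all small $\eps$, and Proposition~\ref{prop_limit} applies.
\end{proof}

\section{Totally real Klein bottles}\label{sec_klein}

In this section, we apply Theorem~\ref{thm_main} to Klein bottles. The first step works for any closed connected nonorientable surface $S\subset\CC$.

By Alexander duality, $H_1(\CC\setminus S;\Z)=\Z/2$, generated by a normal circle of $S$. A small loop around $H$ is contractible in $\CC\setminus S$, so $H_1(\PP\setminus S;\Z)=\Z/2$ as well. We denote the resulting homomorphism by
\[
\lk:\pi_1(\PP\setminus S)\to\Z/2 .
\]

\begin{lemma}\label{lem_crit}
Suppose that $\PP\setminus S$ has a filling $X$ with $b^+(X)=1$ and $b^-(X)\leq1$ such that $H_1(\PP\setminus S;\Z)\to H_1(X;\Z)$ is an isomorphism. Then $\hR S$ contains a curve attached to $S$.
\end{lemma}

\begin{proof}
We have $b_1(X)=0$. Since $H\cdot H=1$, the intersection lattice of $X$ is spanned by $H$ and, if $b^-=1$, by an orthogonal class $H'$ of square $-1$. The class $3H$ (respectively $3H+H'$) is characteristic. So it equals $c_1(\s)$ modulo torsion for some spin$^c$ structure $\s$, and
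\[
c_1(\s)^2=9-b^-=2\chi(X)+3\sigma(X).
\]

Write the restriction of $\s$ to $\PP\setminus S$ as $\s_0\otimes E$. We claim that $c_1(E)=0$ in real cohomology. The space $H_2(\PP\setminus S;\rl)$ is spanned by $H$ and by classes that come from $\CC\setminus S$. On $H$, both $c_1(\s)$ and $c_1(\s_0)$ take the value $3$. A class from $\CC\setminus S$ is annihilated by $c_1(\s_0)$. It also has square zero and is orthogonal to $H$. Since $b^+=1$, it vanishes in $H_2(X;\rl)$, so $c_1(\s)$ annihilates it too. This proves the claim.

Let $L$ be the flat line bundle on $X$ defined by $H_1(X;\Z)=\Z/2$. On $\PP\setminus S$, the class $c_1(L)$ is the Bockstein of $\lk$. It is nonzero because $H^1(\PP\setminus S;\Z)=0$. So at least one of $E$ and $E\otimes L$ is nontrivial. Replacing $\s$ by $\s\otimes L$ if necessary, we may assume that $E$ is nontrivial. This does not change any real Chern class.

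Theorem~\ref{thm_main} now gives a nonzero chain $\Gamma$. For each $p\in\PP\setminus\hR S$, formula \eqref{eq_dual} shows that $\int_\Gamma\eta_p=0$. So $p$ is not in the support $V$ of $\Gamma$. Thus $V$ lies in the compact set $\hR S\subset\CC$, and it is a curve attached to $S$.
\end{proof}

\begin{theorem}\label{thm_klein}
If $K\subset\CC$ is a Klein bottle with normal Euler number zero, then $\hR K$ contains a curve attached to $K$. This applies to every totally real Klein bottle.
\end{theorem}

\begin{proof}
If $K$ is totally real, multiplication by $i$ identifies its tangent and normal bundles. So its normal Euler number is zero.

Let $N$ be a closed tubular neighborhood of $K$, and let $Y=\bdy N$. Since the Euler number vanishes, the normal bundle is the sum of a trivial line and the orientation line of $K$. Now $K$ is a circle bundle over a circle, with a reflection as monodromy. Going once around the base circle also reflects the normal circle. Therefore
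\[
Y=(T^2\times[0,1])/(x,1)\sim(-x,0),\qquad T^2=\rl^2/\Z^2 .
\]
The kernel of $\pi_1(Y)\to\pi_1(N)$ is generated by the normal circle, which is a primitive element of $\pi_1(T^2)=\Z^2$.

Every homomorphism $\Z^2\to\Z/2$ annihilates some primitive element. Choose a primitive $\kappa\in\pi_1(T^2)$ with $\lk(\kappa)=0$. The group $SL_2(\Z)$ commutes with $-1$, so it acts on $Y$ by orientation-preserving diffeomorphisms. It is transitive on primitive elements. Remove $N$ from $\PP$, and glue it back by a diffeomorphism that takes the normal circle to $\kappa$. Call the result $X$.

By van Kampen's theorem, $\pi_1(X)$ is the quotient of $\pi_1(\PP\setminus K)$ by the normal closure of $\kappa$. Since $\lk(\kappa)=0$, the map $H_1(\PP\setminus K;\Z)\to H_1(X;\Z)$ is an isomorphism. Regluing changes neither the Euler characteristic nor the signature. So $b^+(X)=1$ and $b^-(X)=0$, and Lemma~\ref{lem_crit} applies.
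\end{proof}

In the real-analytic case, reflection gives a more precise conclusion.

\begin{cor}\label{cor_analytic}
Let $K\subset\CC$ be a real-analytic totally real Klein bottle. Then there are a compact connected Riemann surface $\Sigma$ with nonempty boundary and a nonconstant map $\Sigma\to\hR K$, holomorphic up to the boundary, that sends $\bdy\Sigma$ into $K$.
\end{cor}

\begin{proof}
Let $V$ be the curve given by Theorem~\ref{thm_klein}. The surface $K$ is the fixed set of an antiholomorphic involution $\iota$ of a neighborhood $U$ of $K$. In suitable local coordinates, $\iota$ is complex conjugation. Alexander's reflection theorem \cite{Al71} says that the closure of a conjugation-invariant analytic curve in the complement of $\rl^n$ is analytic across $\rl^n$. So the closure $V'$ of $(V\cap U)\cup\iota(V\cap U)$ in $U$ is an analytic curve.

The involution lifts to the normalization of $V'$. The preimage of $K$ in the normalization is compact. It consists of the fixed set of the lift, which is a finite union of disjoint circles, and finitely many points over singular points of $V'$.

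Consider a one-sided collar of one of these circles, or a punctured neighborhood of one of these points. By the identity theorem, either it is mapped into $V$, or only a discrete subset of it is. Complete the normalization of $V$ by adding a boundary circle or a point for each collar or neighborhood of the first kind. The result is a compact Riemann surface with boundary. Each of its components has nonempty boundary, since $\CC$ contains no compact curve. We take $\Sigma$ to be any component.
\end{proof}

\section{Other surfaces}\label{sec_other}

We now complete the proof of Theorem~\ref{thm_hull}. By Massey's theorem \cite{Ma69}, the normal Euler number of a projective plane in $\CC$ is $\pm2$, and that of a Klein bottle is $-4$, $0$ or $4$.

\subsection*{Projective planes}
Let $S\subset\CC$ be a projective plane, with tubular neighborhood $N$. Since the Euler number is $\pm2$, the boundary $Y=\bdy N$ is the quotient of $S^3$ by the quaternion group $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$, acting on the left (see \cite{Pr77}).

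The group $Q_8$ has three subgroups of index two. One of them is the kernel of $\pi_1(Y)\to\pi_1(N)=\Z/2$. The kernel of $\lk$ on $\pi_1(Y)$ also has index two, since $\lk$ is nonzero on a normal circle.

Left multiplication by $\frac12(1+i+j+k)$ normalizes $Q_8$. It induces an orientation-preserving diffeomorphism of $Y$ that permutes the three subgroups cyclically. So we can reglue $N$ in such a way that the two kernels are identified. As in the proof of Theorem~\ref{thm_klein}, the resulting filling $X$ has $H_1(X;\Z)\cong H_1(\PP\setminus S;\Z)$, $b^+(X)=1$ and $b^-(X)=0$. Lemma~\ref{lem_crit} proves part (b) of Theorem~\ref{thm_hull}.

\subsection*{Klein bottles with Euler number $4$}
Let $K$ be such a Klein bottle. A smooth conic in $\overline{\PP}$, the plane with reversed orientation, is a sphere of self-intersection $-4$ whose homology class is even. Form the connected sum of the pair $(\PP,K)$ with this pair, inside a tubular neighborhood $N$ of $K$. We obtain a Klein bottle $K'\subset M=\PP\#\overline{\PP}$ that has normal Euler number zero and is null-homologous modulo $2$. In the exact sequence
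\[
H_2(M;\Z)\to H_2(M,M\setminus K';\Z)=\Z/2\to H_1(M\setminus K';\Z)\to0,
\]
the first map is the intersection number with $K'$ modulo $2$, so it vanishes. Thus $H_1(M\setminus K';\Z)=\Z/2$, generated by a normal circle.

Reglue a thin tubular neighborhood of $K'$ as in the proof of Theorem~\ref{thm_klein}. All the changes take place inside $N$, so the result is a filling $X$ of $\PP\setminus K$. The group $H_1(X;\Z)=\Z/2$ is generated by a normal circle of $K$, and $b^+(X)=b^-(X)=1$. Lemma~\ref{lem_crit} applies, and the proof of Theorem~\ref{thm_hull} is complete.

The remaining value, $-4$, is the Euler number of the disc bundle over the Klein bottle that does occur as a rationally convex domain \cite{NeSi16}.

\subsection*{Generic surfaces}
Let $S\subset\CC$ be a closed connected surface with Euler characteristic $\chi$ and normal Euler number $e$. Suppose that all of its complex tangencies are elliptic or hyperbolic. Then {\em either the normal disc bundle of $S$ is diffeomorphic to a rationally convex strictly pseudoconvex domain in $\CC$, or $\hR S$ contains a curve attached to $S$.}

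Indeed, by \cite{NeSi16}, the first alternative fails only if $\chi+e>0$, or if $S$ is nonorientable and $(\chi,e)$ is $(0,0)$ or $(1,-2)$. The last two cases are covered by Theorem~\ref{thm_hull}.

The number of elliptic points minus the number of hyperbolic points is $\chi+e$ \cite{La72}. So, if $\chi+e>0$, then $S$ has an elliptic point. Near it there are small analytic discs, smooth up to the boundary, whose boundaries are contractible loops in $S$ \cite{Bi65,KeWe82}. By the argument principle, these discs lie in $\hR S$.

\end{document}
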